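\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,url,hyperref}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=30mm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\PV}{\mathsf{P}}
\newcommand{\EV}{\mathsf{E}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[Cutoff for tensor product Markov chains]{Cutoff for tensor product Markov chains on arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

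\begin{abstract} We prove that the Markov chain given by tensoring with an irreducible representation of a finite group $G$ has a cutoff if and only if it satisfies Peres' product condition, provided that its mixing time grows faster than $\log\log|G|$. This proviso is optimal. For quasirandom groups, including simple groups, the product condition holds automatically. The proof rests on a noncommutative sharp threshold theorem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Several natural tensor product Markov chains are known to reach equilibrium abruptly, that is, to have a cutoff \cite{Dia}. Fulman \cite{F} found examples for symmetric and general linear groups, and Fulman, Larsen, and Tiep \cite{FLT} proved cutoff for the Weil representations of linear, unitary, and symplectic groups. These proofs use exact character formulas. For a general irreducible representation of a simple group of Lie type, the character bounds of Larsen and Tiep \cite{LT} give the order of magnitude of the mixing time. See \cite{BDLT} for background and modular analogues, and \cite{Se} for chains which mix in bounded time.

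We recall the definition. Let $\eta$ be a complex representation of a finite group $G$. Write $d_\lambda$ for the dimension of $\lambda$ and $m_\rho(\cdot)$ for the multiplicity of $\rho$. The chain moves on the set $\Irr(G)$ of irreducible representations according to
\begin{equation}\label{def} K(\lambda,\rho)=\frac{m_\rho(\lambda\otimes\eta)\,d_\rho}{d_\lambda d_\eta}. \end{equation}
Started at the trivial representation, after $r$ steps it picks an isotypic component of the tensor power $\eta^r$ with probability proportional to its dimension. The Plancherel measure $\pi(\rho)=d_\rho^2/|G|$ is stationary, and the eigenvalues of $K$ are the character ratios $\chi^\eta(g)/d_\eta$. Let $t$ be the mixing time, and let $e^{-\gamma}$ be the largest absolute value, other than $1$, of a character ratio.

In this paper we show that cutoff is a general feature of these chains. Theorem \ref{main} states that for {\it any} sequence of finite groups and irreducible representations with $t/\log\log|G|\to\infty$,
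\[ \text{there is a cutoff if and only if }\ \gamma t\to\infty. \]
Reversibility is not assumed, and Theorem \ref{general} is a version for reducible $\eta$. The hypothesis on $t$ cannot be weakened to $t\geq C\log\log|G|$, however large the constant $C$ is (Theorem \ref{example}). If $G$ is quasirandom, the condition $\gamma t\to\infty$ holds by itself. So for non-abelian simple groups of growing order, {\it every} sequence of nontrivial irreducible representations with
\[ \log d_\eta=o\left(\frac{\log|G|}{\log\log|G|}\right) \]
gives a cutoff (Corollary \ref{simple}). This uses neither character estimates nor the classification of finite simple groups.

The condition $\gamma t\to\infty$ is the {\it product condition}, which Peres proposed as a criterion for cutoff. Examples of Aldous and Pak show that it is not sufficient for general Markov chains \cite[Chapter 18]{LPW}. Salez \cite{Sa} and Pedrotti and Salez \cite{PS}, \cite{PS2} proved that certain strengthenings of it are sufficient. For instance, for non-negatively curved chains with symmetric support it is enough that the product of the spectral gap and the mixing time be much larger than $\log(1/K_{\min})$, where $K_{\min}$ is the least positive transition probability. That requirement already fails for the Weil representations. Blachar, Hermon, and Salez \cite{BHS} recently showed that the product condition itself characterizes cutoff for continuous time walks on abelian groups whose inverse jump rates are $O(\log|G|)$.

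As in \cite{Sa}, we study the fluctuations of the logarithm of the density of the chain. We treat mixing as a threshold phenomenon. By the work of Friedgut and Bourgain \cite{Fr}, and of Keevash, Lifshitz, Long, and Minzer \cite{KLLM}, a coarse threshold on a product space is always caused by a bounded number of coordinates. A tensor product chain comes with no such product space. Its coordinates are the tensor factors of $\eta^r$, and observables attached to overlapping sets of factors do not commute. We therefore prove a sharp threshold theorem for operators (Theorem \ref{threshold}). Like the quantum junta theorem of Rouz\'e, Wirth, and Zhang \cite{RWZ} it uses $L^1$ influences, but it is uniform in the dimension of the factors, which is essential here. Section \ref{few} supplies the other ingredient, namely that a bounded number of tensor factors cannot have a large effect.

Our method does not locate the cutoff, and we do not estimate its window. For Weil representations the results of \cite{FLT} are thus more precise.

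We end with some conventions. In asymptotic statements, all objects depend on an index which is suppressed and tends to infinity. We write $\PV$, $\EV$, $\Var$ for probability, expectation, and variance, $\nu(z)$ for the integral of a function $z$ against a measure $\nu$, and $[n]=\{1,\dots,n\}$. For operators, $\Tr$ is the trace, $\tau$ is the trace normalized by $\tau(1)=1$, $\|\cdot\|$ is the operator norm, and $\|A\|_p=\tau(|A|^p)^{1/p}$.

\section{Tensor product Markov chains: basic estimates}\label{basic}

Let $\eta$ be a unitary representation of $G$ on $V$. Put $\phi^\alpha=\chi^\alpha/d_\alpha$ for any representation $\alpha$, and $\phi=\phi^\eta$. Let $K_\alpha$ be the chain \eqref{def} with $\alpha$ in place of $\eta$. We let $X_0,X_1,\dots$ be the chain $K=K_\eta$ started at the trivial representation, and $K^r$ the distribution of $X_r$.

Let $Z$ be the subgroup of elements acting on $V$ by scalars. We always assume that $Z\neq G$, so that
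\[ e^{-\gamma}=\max_{g\notin Z}|\phi(g)|. \]
On every constituent of $\eta^r$, each $g\in Z$ acts by $\phi(g)^r$. Let $e_r$ be the indicator function of the irreducible representations with this property, and let $\pi_r$ be Plancherel measure conditioned on them. In the main case $Z=1$, this is just $\pi$. Define
\[ \dist(r)=\|K^r-\pi_r\|_{\mathsf{TV}},\qquad t(\epsilon)=\min\{r:\dist(r)\leq\epsilon\},\qquad t=t(1/4). \]
A sequence of chains has a {\it cutoff} if $t(\epsilon)/t\to1$ for every $0<\epsilon<1$. The chain started at $\lambda$ has distribution $K^rK_\lambda$ at time $r$, so the trivial representation is the worst starting point.

We identify a function $z$ on $\Irr(G)$ with the central element $\sum_g\hat z(g)g$ of $\mathbb{C}G$ which acts on $\lambda$ by $z(\lambda)$. Thus $z(\lambda)=\sum_g\hat z(g)\phi^\lambda(g)$, and the orthogonality relations give $\pi(z)=\hat z(1)$ and $\pi(|z|^2)=\sum_g|\hat z(g)|^2$. For example, $\hat e_r$ equals $\bar\phi^r/|Z|$ on $Z$ and vanishes elsewhere. Put $\nu=|Z|\pi$, so that $\pi_r=e_r\nu$, and define
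\[ K^r=f_r\nu,\qquad Y_r=\log f_r(X_r),\qquad I_r=\log(1+f_r(X_r)). \]
Note that $0\leq I_r\leq 2\log|G|$, and that $I_r$ is an increasing, convex, $1$-Lipschitz function of $Y_r$.

\begin{lemma}\label{fourier} We have $(z\nu)K_\alpha=z'\nu$, where $\hat z'=\overline{\phi^\alpha}\hat z$. In particular $\nu K_\alpha=\nu$, $\pi_rK=\pi_{r+1}$, and $\hat f_r=\bar\phi^r/|Z|$.
\end{lemma}

\begin{proof} If $\alpha^*$ is the dual of $\alpha$, then $\nu(\lambda)K_\alpha(\lambda,\rho)=\nu(\rho)K_{\alpha^*}(\rho,\lambda)$ and $\sum_\lambda K_{\alpha^*}(\rho,\lambda)\phi^\lambda=\phi^\rho\overline{\phi^\alpha}$. This gives the first assertion. For the last, note that $\hat f_0=1/|Z|$.
\end{proof}

It follows that $\dist(r)$ is non-increasing, and that the function $\lambda\mapsto\phi^\lambda(g)$ has mean
\begin{equation}\label{means} \phi(g)^r\ \text{ under }K^r,\qquad \phi(g)^r1_Z(g)\ \text{ under }\pi_r. \end{equation}

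Part (iv) of the next proposition is the usual truncation argument, as in \cite{Sa}.

\begin{prop}\label{bounds} For all $r,j\geq1$ and $b>0$, the following hold.
\begin{enumerate}[\rm(i)]
\item $\dist(r)\geq\frac12e^{-\gamma r}$.
\item $\dist(r)\geq1-d_\eta^{2r}/|G:Z|$.
\item $\dist(r)\geq1-2\EV(e^{-I_r})$.
\item $\dist(r+j)\leq\PV(I_r>b)+\frac12e^{b/2-\gamma j}$.
\end{enumerate}
\end{prop}

\begin{proof} Part (i) follows from \eqref{means}, since $|\phi^\lambda(g)|\leq1$. For (ii), the constituents of $\eta^r$ satisfy $\sum d_\lambda^2\leq d_\eta^{2r}$. For (iii), note that $1-\dist(r)=\EV\min(1,e^{-Y_r})$.

For (iv), let $p=\PV(I_r>b)$, and let $z$ equal $f_r$ where $\log(1+f_r)\leq b$ and $0$ elsewhere. Then $\nu(z)=1-p$ and $\nu(z^2)\leq e^b$. Since $z=ze_r$, we have $\hat z=(1-p)\hat e_r$ on $Z$. So the coefficients of $z_0=z-(1-p)e_r$ vanish on $Z$ and agree with $\hat z$ elsewhere. By Lemma \ref{fourier}, $j$ steps take $z_0\nu$ to a signed measure $z_j\nu$ with $\nu(z_j^2)\leq e^{b-2\gamma j}$. As $z_j$ is supported on a set of $\nu$-measure $1$, we get $\nu(|z_j|)\leq e^{b/2-\gamma j}$. Finally, $K^r-\pi_r-z_0\nu$ is a difference of two positive measures of mass $p$.
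\end{proof}

Let $\PV^r_\alpha$ be the distribution of a pair $(\lambda,\rho)$, where $\lambda$ is chosen from $K^r$ and then $\rho$ from $K_\alpha(\lambda,\cdot)$. When $\alpha$ is given as a subrepresentation of $\eta^k$, we put
\[ \Delta=\log f_r(\lambda)-\log f_{r+k}(\rho), \]
which is almost surely finite. Since $\nu K_\alpha=\nu$, we have $\EV^r_\alpha(e^{-\Delta})\leq\nu(f_{r+k})=1$. Also $\EV(e^{-Y_r})\leq\nu(e_r)=1$. So for $c\geq0$, Markov's inequality gives
\begin{equation}\label{markov}
\PV^r_\alpha(\Delta<-c)\leq e^{-c},\qquad \PV(I_{r+k}>I_r+c)\leq e^{-c},\qquad \PV(Y_r<-c)\leq e^{-c}.
\end{equation}
Let $w$ be the least value of $m_\sigma(\eta)d_\sigma/d_\eta$ over the irreducible constituents $\sigma$ of $\eta$. Thus $w=1$ if $\eta$ is irreducible, and in general
\begin{equation}\label{weight} \PV^r_\sigma\leq w^{-1}\PV^r_\eta\quad\text{for every constituent }\sigma\text{ of }\eta. \end{equation}

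By \eqref{markov}, $I_r$ is nearly decreasing. The next lemma controls its steps.

\begin{lemma}\label{energy} For $a\geq4$, put $S_r=I_r-I_{r+1}$, $D_r=e^{-I_{r+1}/a}-e^{-I_r/a}$, and $\cE_r(a)=\EV(D_r)$. Then $\cE_r(a)\geq0$ and $\sum_r\cE_r(a)\leq1$. Moreover:
\begin{enumerate}[\rm(i)]
\item $\EV(D_r1_{S_r\geq2})+a\,\EV(D_r^21_{S_r<2})\leq20\,\cE_r(a)$.
\item $\PV(I_r\leq3a,\ S_r\geq s)\leq20e^6a(s^{-1}+s^{-2})\,\cE_r(a)$ for every $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof} From $\nu K=\nu$ we get $\EV(e^{-Y_r}\mid X_{r+1})\leq e^{-Y_{r+1}}$. Jensen's inequality for $y\mapsto y/(1+y)$ then gives $\EV(e^{-S_r}\mid X_{r+1})\leq1$. Write $B=e^{-I_{r+1}/a}\leq1$ and $y=e^{-S_r/a}$, so that $D_r=B(1-y)$. It follows that
\[ \cE_r(a)\geq\EV(B\,c(y)),\qquad\text{where }c(y)=1-y-\frac{1-y^a}{a}. \]
If $S_r\geq2$, then $1-y\geq1-e^{-2/a}\geq\frac{3}{2a}$, so $c(y)\geq(1-y)/3$. Next, $c(1)=c'(1)=0$, and $c''(y)=(a-1)y^{a-2}\geq a/10$ for $y\geq e^{-2/a}$. So $c(y)\geq a(1-y)^2/20$ if $S_r<2$. This proves (i) and shows that $\cE_r(a)\geq0$. The sum over $r$ telescopes. Finally, on the event in (ii) we have $D_r=e^{-I_r/a}(e^{S_r/a}-1)\geq e^{-3}s/a$, so (ii) follows from (i).
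\end{proof}

Lastly, we realize the chain by operators on $V^{\otimes n}$. For $S\subseteq[n]$, let $z_S$ be the action of $z\in\mathbb{C}G$ when $G$ acts diagonally on the factors in $S$ and trivially on the others. For central $z,z'$, the operators $z_S$ and $z'_{S'}$ commute if $S\subseteq S'$. Let $\tau_S$ be the normalized partial trace over the factors in $S$, regarded as a map from $\End(V^{\otimes n})$ to itself.

\begin{lemma}\label{operator} Let $U,J\subseteq[n]$ be disjoint, with $|U|=r$. For any function $\Phi$ on $\Irr(G)^2$,
\[ \tau_U\Bigl(\sum_{\lambda,\rho}\Phi(\lambda,\rho)(1_\lambda)_U(1_\rho)_{U\cup J}\Bigr)=\zeta_J,\qquad\text{where }\zeta(\sigma)=\EV^r_\sigma(\Phi). \]
The same holds with $V^{\otimes U}$ replaced by the regular representation and $K^r$ by $\pi$.
\end{lemma}

\begin{proof} We may assume that $\Phi(\lambda,\rho)=z(\lambda)z'(\rho)$. The left side is then $\sum_{g,h}\hat z(g)\hat z'(h)\phi(gh)^rh_J$. By \eqref{means},
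\[ \EV^r_\sigma(\Phi)=\sum_\lambda K^r(\lambda)z(\lambda)\sum_h\hat z'(h)\phi^\lambda(h)\phi^\sigma(h)=\sum_{g,h}\hat z(g)\hat z'(h)\phi(gh)^r\phi^\sigma(h), \]
as required. For the regular representation, replace $\phi(gh)^r$ by $1_{gh=1}$.
\end{proof}

\section{Cutoff for arbitrary finite groups}

Our main result is the following.

\begin{theorem}\label{main} Consider a sequence of finite groups $G$ and irreducible representations $\eta$ of dimension greater than $1$, such that $t/\log\log|G|\to\infty$. The chains given by tensoring with $\eta$ have a cutoff if and only if $\gamma t\to\infty$.
\end{theorem}

We deduce it from a statement about arbitrary representations.

\begin{theorem}\label{general} Consider a sequence of finite groups $G$ and representations $\eta$ with $t\to\infty$, and put $L=\log(t+\gamma^{-1}\log|G|)$. If $\gamma t\to\infty$ and $L=o(wt)$, then there is a cutoff.
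\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}] If $\gamma t$ is bounded along a subsequence, then $\dist(2t)$ is bounded away from $0$ there by Proposition \ref{bounds}(i), so there is no cutoff. If $\gamma t\to\infty$, then eventually $L\leq\log(t+t\log|G|)=o(t)$, and Theorem \ref{general} applies with $w=1$.
\end{proof}

The proof of Theorem \ref{general} uses Propositions \ref{large} and \ref{small} and Theorem \ref{threshold}, which are proved independently in the last two sections.

\begin{proof}[Proof of Theorem \ref{general}] Suppose that there is no cutoff. After passing to a subsequence, there are constants $\epsilon,\delta>0$ and an interval $[r_0,r_0+4j]\subseteq[t/2,2t]$, with $j=\lceil\delta t\rceil$, on which $\epsilon\leq\dist(r)\leq1-\epsilon$. Put $A=\log(4/\epsilon)$. Since $\gamma j\to\infty$, parts (iii) and (iv) of Proposition \ref{bounds} give
\[ \PV(I_r\leq A)\geq\epsilon/4,\qquad\PV(I_r>\gamma j)\geq\epsilon/4\qquad(r_0\leq r\leq r_0+3j). \]
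Let $\ell=\sqrt{wt\log t}$. Since $\log t\leq L=o(wt)$, we have $\log t=o(\ell)$ and $\ell=o(wt)$. Put $r_1=r_0+j$. Passing to a further subsequence, and decreasing $\epsilon$ while keeping $A$ fixed, we may assume that one of two cases holds.

Case 1 is that $\PV(I_{r_1}>2\ell)\geq\epsilon$. Then $\PV(I_r>\ell)\geq\epsilon/4$ for $r\leq r_1$, by \eqref{markov}. We put $b=\max(\gamma j,\ell)$ and $W=[r_0,r_1]$.

Case 2 is that $\PV(I_{r_1}>2\ell)\to0$. Then $\PV(I_r>3\ell)\to0$ uniformly for $r\geq r_1$, by \eqref{markov}. We put $b=\gamma j$ and $W=[r_1+j,r_1+2j]$.

In both cases $b\to\infty$. Let $\psi_r=(1+f_r)^{-1/b}$, so that $\psi_r(X_r)=e^{-I_r/b}$. For $n\in W$, each of the events $\psi_n(X_n)\geq e^{-A/b}$ and $\psi_n(X_n)\leq e^{-1}$ has probability at least $\epsilon/4$. We will get a contradiction by finding $n\in W$ with
\begin{equation}\label{goal} \Var(\psi_n(X_n))\to0. \end{equation}

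\smallskip
First we choose $n$. Since $b\geq\gamma$, there is a positive integer $M=O(L)$ such that $b+I_r<2^Mb$ always. By Lemma \ref{energy}, the non-negative numbers
\[ \cE^*_r=\cE_r(b)+\cE_r(\ell)+\frac1M\sum_{i=0}^{M-1}\cE_r(2^ib) \]
have sum at most $3$. So $\sum_n\sum_{k=1}^n2^{-k}\cE^*_{n-k}\leq3$, and we can choose $n\in W$ for which the inner sum is at most $3/j$. Then
\begin{equation}\label{good} \cE^*_{n-k}=O(1/t)\quad\text{for each fixed }k\geq1. \end{equation}

We apply Theorem \ref{threshold} to $F=(\psi_n)_{[n]}$ and $F_k=(\psi_{n-k})_{[n-k]}$. Its conclusion is exactly \eqref{goal}. Under $\tau$, the operator $F-F_1$ has the distribution of $D_{n-1}$, with $a=b$. Splitting it according to whether $S_{n-1}\geq2$, we get from Lemma \ref{energy}(i) and \eqref{good} that
\[ F-F_1=u+v,\qquad\|u\|\leq1,\qquad\|u\|_1=O(1/n),\qquad\|v\|_2^2=O(1/(bn)). \]
This gives hypothesis (i) of Theorem \ref{threshold}.

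Hypothesis (ii) says that for fixed $k\geq1$ and $\kappa>0$, the spectral projection of $\tau_{[n-k]}((F-F_k)^2)$ for $[\kappa,\infty)$ has normalized trace $o(n^{-k})$. Suppose that this fails, and put $r=n-k$. By Lemma \ref{operator}, along a subsequence there is a sum $\alpha$ of isotypic components of $\eta^k$ with
\begin{equation}\label{bad} d_\alpha/d_\eta^k\geq n^{-k-1},\qquad\EV^r_\alpha\bigl((\psi_n(\rho)-\psi_r(\lambda))^2\bigr)\geq\kappa. \end{equation}
Write $I=\log(1+f_r(\lambda))$. If $|\Delta|\leq\theta(b+I)$ with $\theta\leq1/2$, then the mean value theorem gives $|\psi_n(\rho)-\psi_r(\lambda)|\leq\theta ye^{1-y/2}\leq2\theta$, where $y=1+I/b$. The lower tail of $\Delta$ is bounded in \eqref{markov}. So to contradict \eqref{bad}, it is enough to show that
\begin{equation}\label{claim} \PV^r_\alpha\bigl(\Delta>2k\theta(b+I)\bigr)\to0\quad\text{for each fixed }\theta>0. \end{equation}

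\smallskip
Suppose that we are in Case 1, so that $\log t=o(b)$. We estimate
\[ p=\PV\bigl(Y_r-Y_{r+1}>\theta(b+I_r)\bigr). \]
Outside an event of probability at most $e^{-\theta b/2}=o(1/t)$ we have $Y_{r+1}\geq-\theta b/2$, and hence $I_{r+1}\leq Y_{r+1}+\theta b/2+1$. As $I_r\geq Y_r$, the event defining $p$ then forces $S_r\geq\theta(b+I_r)/3$. For some $a=2^ib$ with $0\leq i<M$ we have $a\leq b+I_r<2a$, so that $I_r\leq3a$ and $S_r\geq\theta a/3$. By Lemma \ref{energy}(ii) and \eqref{good},
\[ p\leq o(1/t)+O\Bigl(\sum_{i<M}\cE_r(2^ib)\Bigr)=O(L/t)=o(w). \]
Proposition \ref{large}, with $B=\theta(b+I)$ and $c=\theta b$, bounds the probability in \eqref{claim} by
\[ 2k\bigl(p/w+n^{k+1}e^{-\theta b}\bigr), \]
which tends to $0$.

\smallskip
Suppose next that we are in Case 2. Let $r\leq s<n$, and let $\sigma$ be an irreducible constituent of $\eta$. Fix $\theta',c>0$. By convexity, the conditions $Y_s\geq-c$ and $Y_s-Y_{s+1}>\theta'$ imply that $S_s\geq\theta''$, for a constant $\theta''>0$ depending only on $\theta'$ and $c$. The distribution of $\lambda$ under $\PV^s_\sigma$ is $K^s$. So by \eqref{markov} and \eqref{weight},
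\[ \PV^s_\sigma(\Delta>\theta')\leq e^{-c}+\PV(I_s>3\ell)+w^{-1}\PV(I_s\leq3\ell,\ S_s\geq\theta''). \]
The second term tends to $0$ because $s\geq r_1$. The third is $O(\ell/(wt))=o(1)$, by Lemma \ref{energy}(ii) and \eqref{good}. Since $\theta'$ and $c$ were arbitrary, $\max_\sigma\EV^s_\sigma((1-e^{-\Delta})_+)\to0$. Proposition \ref{small} now gives $\EV^r_\alpha|1-e^{-\Delta}|\to0$, which implies \eqref{claim}.
\end{proof}

\begin{remark} For $q$ odd, the Weil representation of $\mathrm{Sp}_{2n}(q)$ has two constituents, of dimensions $(q^n\pm1)/2$, and $\gamma=\frac12\log q$. So $w\geq1/3$, and $t\geq n$ by Proposition \ref{bounds}(ii). Thus Theorem \ref{general} recovers the existence of the cutoff of \cite{FLT} as $n\to\infty$, without any enumeration of fixed spaces or of products of transvections.
\end{remark}

\section{Cutoff for quasirandom groups}

For irreducible $\eta$, let $D(\eta)$ be the least dimension of a nontrivial constituent of $\eta\otimes\eta^*$. This is at least $D(G)$, the least dimension of a nontrivial irreducible representation of $G$. Following Gowers \cite{Go}, a sequence of groups is {\it quasirandom} if $D(G)\to\infty$.

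The next bound uses a character ratio as a test function, as in \cite{FLT}. Schur orthogonality takes the place of their computation of products of conjugacy classes.

\begin{prop}\label{lower} If $\eta$ is irreducible, then
\[ \dist(r)\geq1-\frac{4(2\gamma r+1)e^{2\gamma r}}{\sqrt{D(\eta)}}. \]
\end{prop}

\begin{proof} Write $D=D(\eta)$. Choose $g\notin Z$ with $|\phi(g)|=e^{-\gamma}$, and let $T(\lambda)=\phi^\lambda(g)$. If $h$ is a uniformly random conjugate of $g$, then $|T(\lambda)|^2=\EV\phi^\lambda(gh^{-1})$. So by \eqref{means},
\[ \Var_{K^r}(T)=\EV\bigl(\phi(gh^{-1})^r-|\phi(g)|^{2r}\bigr)\leq r\,\EV\bigl|\phi(gh^{-1})-|\phi(g)|^2\bigr|=r\,\EV|\tau(A_gA_h^*)|, \]
where $A_g=\eta(g)-\phi(g)\cdot1$. Under conjugation, the traceless endomorphisms of $V$ form an orthogonal sum of irreducible modules of dimension at least $D$. Applying Schur orthogonality to each summand gives
\[ \EV|\tau(A_gA_h^*)|\leq\frac{\|A_g\|_2^2}{\sqrt D}=\frac{1-e^{-2\gamma}}{\sqrt D}\leq\frac{2\gamma}{\sqrt D}. \]
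The operators $A_h$ span a nonzero submodule, and the line through $A_h$ depends only on $hZ$. So $gZ$ has at least $D$ conjugates in $G/Z$. By \eqref{means}, $\pi_r(|T|^2)\leq\PV(h\in gZ)\leq1/D$. The mean of $T$ under $K^r$ has absolute value $e^{-\gamma r}$. Now apply Chebyshev's inequality to the event $|T|<e^{-\gamma r}/2$ under both measures.
\end{proof}

\begin{theorem}\label{auto} If $\eta$ is irreducible, $D(\eta)\to\infty$, and $t/\log\log|G|\to\infty$, then there is a cutoff.
\end{theorem}

\begin{proof} Since $\dist(t)\leq1/4$, Proposition \ref{lower} forces $\gamma t\to\infty$. Apply Theorem \ref{main}.
\end{proof}

\begin{cor}\label{simple} For a quasirandom sequence of groups, every sequence of nontrivial irreducible representations with $\log d_\eta=o(\log|G:Z|/\log\log|G|)$ gives a cutoff. This applies in particular to non-abelian simple groups with $|G|\to\infty$, for which $Z=1$.
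\end{cor}

\begin{proof} Proposition \ref{bounds}(ii) gives $2t\log d_\eta\geq\log(\frac34|G:Z|)$, so Theorem \ref{auto} applies. By Jordan's theorem, a finite subgroup of $\mathrm{GL}_D(\mathbb{C})$ has an abelian normal subgroup of index bounded in terms of $D$. Hence non-abelian simple groups of growing order are quasirandom.
\end{proof}

For example, the corollary covers all nontrivial irreducible representations of the alternating group $A_n$ of dimension $e^{o(n)}$, and all those of $\mathrm{PSL}_n(q)$, with $q$ fixed, of dimension $q^{o(n^2/\log n)}$.

\section{Chains without cutoff}

We now show that the hypothesis of Theorem \ref{main} is optimal. As in Pak's example, a rare event will bring the chain to equilibrium at once. Since $\eta$ has to be irreducible, we make this event a coincidence among several steps.

\begin{theorem}\label{example} For every $C>0$, there is a sequence of finite groups and irreducible representations with $Z=1$, $t\to\infty$, $\gamma t\to\infty$, and $t\geq C\log\log|G|$, which has no cutoff.
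\end{theorem}

\begin{proof} Fix an integer $b\geq2$ and let $m\to\infty$. Put $\Gamma=\ZZ/m\times\ZZ/b$, $u=bm^{1-1/b}$, and $s=\lceil2u\rceil$. Call the sets $\{i\}\times\ZZ/b$ {\it rows}, and call a subset of $\Gamma$ a {\it transversal} if it meets each row once.

We claim that there is a translation invariant family $\Omega$ of transversals with
\begin{equation}\label{omega} \log|\Omega|\leq\frac{s\log b}{b-1}+O(\log m), \end{equation}
such that every set of at most $s$ points which contains no row is disjoint from some member of $\Omega$. Indeed, $1-j/b\geq b^{-j/(b-1)}$ for $0\leq j\leq b-1$. So a random transversal avoids such a set with probability at least $p=b^{-s/(b-1)}$. There are at most $(mb+1)^s$ such sets. Hence some family of $\lceil2p^{-1}s\log(mb+1)\rceil$ transversals works, and we add all their translates.

Let $q$ be a power of $2$ with $m|\Omega|\leq q<2m|\Omega|$. The group $H=\mathbb{F}_q\rtimes\mathbb{F}_q^\times$ has an irreducible representation $\sigma$ of dimension $q-1$. It has Plancherel measure $1-1/q$, and $|\phi^\sigma|\leq1/2$ away from the identity. Let $N=H^\Omega$ and $G=N\rtimes\Gamma$. For $x\in\Gamma$, let $\sigma_x\in\Irr(N)$ have factor $\sigma$ at those $\omega$ which contain $x$, and trivial factors elsewhere.

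If $x\neq y$, some member of $\Omega$ avoids $y$ and the points other than $x$ in the row of $x$. So the $\sigma_x$ are distinct, and $\eta=\mathrm{Ind}_N^G\sigma_0$ is irreducible. Its character vanishes outside $N$, and $\eta|_N=\bigoplus_x\sigma_x$. Each $\omega$ contains a fraction $1/b$ of $\Gamma$, so $|\phi(g)|\leq1-\frac1{2b}$ for $g\neq1$. Thus $Z=1$ and $\gamma\geq\frac1{2b}$.

For $r\geq1$, the element $f_r$ lies in $\mathbb{C}N$, and $2\dist(r)=\|f_r-1\|_1$ in the regular representation. So $\dist(r)$ is also the distance for the chain of $\eta|_N$ on $\Irr(N)$. That chain tensors with $\sigma_{x_1},\dots,\sigma_{x_r}$, for independent uniform $x_i\in\Gamma$. Given the $x_i$, the coordinates $\omega$ are independent. A coordinate containing no $x_i$ is trivial, and the distribution of any other is within $1/q$ of Plancherel measure. Since $|\Omega|/q\leq1/m$, the choice of $\Omega$ gives
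\[ \dist(r)=\PV(\{x_1,\dots,x_r\}\text{ contains no row})+O(1/m)\qquad(1\leq r\leq s). \]

Let $r\sim yu$ with $0<y<2$. A given set of bounded size $h$ lies in $\{x_1,\dots,x_r\}$ with probability $(1+o(1))(r/(mb))^h$. So the $j$th factorial moment of the number of rows contained in $\{x_1,\dots,x_r\}$ tends to $y^{bj}$. This number is therefore asymptotically Poisson, and $\dist(r)\to\exp(-y^b)$. Hence there is no cutoff, and $t\geq u$ for large $m$. By \eqref{omega},
\[ \log\log|G|\leq(2+o(1))\frac{u\log b}{b-1}, \]
and it remains to take $b$ large in terms of $C$.
\end{proof}

\section{Tensoring with subrepresentations of a small tensor power}\label{few}

In this section $\alpha$ is a nonzero sum of isotypic components of $\eta^k$, and $P$ is the orthogonal projection of $V^{\otimes k}$ onto it. We give two ways to bound the effect of tensoring with $\alpha$ by the effect of tensoring with $\eta$. The point is that $\tau(P)=d_\alpha/d_\eta^k$ may be very small.

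The first bound is a tail version of the submodularity of entropy, familiar from random walks on groups \cite{KV} and from quantum information theory \cite{LR}.

\begin{prop}\label{large} Let $B$ be a real function on $\Irr(G)$, let $c\geq0$, and put $p=\PV(Y_r-Y_{r+1}>B(X_r))$. Then
\[ \PV^r_\alpha\bigl(\Delta>k(B(\lambda)+c)\bigr)\leq2k\left(\frac pw+\frac{d_\eta^k}{d_\alpha}e^{-c}\right). \]
\end{prop}

\begin{proof} We work on $V^{\otimes(r+k)}$, with $P$ acting on the last $k$ factors. Let $U=[r]$, and write $Y_S=(\log f_{|S|})_S$. This makes sense because $f_{|S|}$ is positive on the constituents of $\eta^{|S|}$. For $1\leq i\leq k$, define spectral projections
\[ R_i=1\{Y_U-Y_{U\cup\{r+i\}}>B_U\},\qquad R_i'=1\{Y_{[r+i-1]}-Y_{[r+i]}>B_U+c\}. \]
The operators attached to the nested sets $[r],\dots,[r+k]$ commute. So the projection for the event in the proposition is at most $\sum_iR_i'$. By Lemma \ref{operator}, the probability of this event is at most $\sum_i\tau(R_i'P)/\tau(P)$. Now
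\[ \tau(R_i'P)=\|R_i'P\|_2^2\leq2\|R_i'R_iP\|_2^2+2\|R_i'(1-R_i)P\|_2^2\leq2\tau(R_iP)+2\tau(R_i'(1-R_i)). \]
By Lemma \ref{operator} and \eqref{weight}, $\tau_U(R_i)\leq p/w$, so $\tau(R_iP)\leq\tau(P)p/w$. It remains to show that
\begin{equation}\label{ssa} \tau(R_i'(1-R_i))\leq e^{-c}. \end{equation}

Define
\[ \mu(\lambda,\rho,\lambda',\rho')=\tau\bigl((1_\lambda)_U\,(1_\rho)_{U\cup\{r+i\}}\,(1_{\lambda'})_{[r+i-1]}\,(1_{\rho'})_{[r+i]}\bigr). \]
The first and last projections commute with all four. So this is the trace of a product of two projections, and $\mu$ is a probability measure. The left side of \eqref{ssa} is the $\mu$-probability of an event on which
\[ \Theta=\frac{f_{r+1}(\rho)f_{r+i-1}(\lambda')}{f_r(\lambda)f_{r+i}(\rho')}>e^c. \]
It is therefore enough to prove that $\mu(\Theta)\leq1$.

Define $\mu_0$ in the same way as $\mu$, with $V^{\otimes U}$ replaced by the regular representation. The two measures have the same conditional distribution given $\lambda$, so $\mu=|Z|f_r(\lambda)\mu_0$. Let $z=1/f_{r+i}$ where $f_{r+i}>0$, and $z=0$ elsewhere. Then
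\begin{align*}
\mu(\Theta)&\leq|Z|\,\mu_0\bigl(f_{r+1}(\rho)f_{r+i-1}(\lambda')z(\rho')\bigr)\\
&=|Z|\sum_{ghl=1}\hat f_{r+1}(g)\hat f_{r+i-1}(h)\hat z(l)\,\phi(gl)\,\phi(hl)^{i-1}.
\end{align*}
If $ghl=1$, then $\phi(gl)=\bar\phi(h)$ and $\phi(hl)=\bar\phi(g)$. So by Lemma \ref{fourier} the last expression equals
\[ |Z|\sum_{ghl=1}\hat f_{r+i}(g)\hat f_{r+i}(h)\hat z(l)=\nu(f_{r+i}^2z)=1. \qedhere \]
\end{proof}

Proposition \ref{large} is useful only for $c>\log(d_\eta^k/d_\alpha)$. The second bound has no such restriction, but it needs single steps to have a very small effect.

\begin{prop}\label{small} With $\sigma$ running over the irreducible constituents of $\eta$,
\[ \EV^r_\alpha|1-e^{-\Delta}|\leq2\sum_{s=r}^{r+k-1}\max_\sigma\EV^s_\sigma\bigl((1-e^{-\Delta})_+\bigr). \]
\end{prop}

\begin{proof} We work on $\mathbb{C}G\otimes V^{\otimes k}$, numbering the factors $0,1,\dots,k$. Write $z_{(i)}$ for the action of $z$ on the factors $0,\dots,i$, and put $A_i=(f_{r+i})_{(i)}$. These operators commute. By Lemma \ref{operator},
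\begin{align*}
\EV^r_\alpha|1-e^{-\Delta}|&\leq\sum_{\lambda,\rho}\nu(\lambda)K_\alpha(\lambda,\rho)|f_r(\lambda)-f_{r+k}(\rho)|\\
&=|Z|\frac{\tau(|A_0-A_k|P)}{\tau(P)}\leq|Z|\sum_{i=1}^k\bigl\|\tau_{\{0\}}(|A_{i-1}-A_i|)\bigr\|.
\end{align*}
For central $z,z'$ we have
\[ \tau_{\{0\}}(z_{(i-1)}z'_{(i)})=\sum_h\hat z(h^{-1})\hat z'(h)h_{\{i\}}, \]
because the group elements cancel on the factors $1,\dots,i-1$. So by linearity, $\tau_{\{0\}}(|A_{i-1}-A_i|)$ may be computed with those factors deleted. Put $s=r+i-1$. Lemma \ref{operator} shows that $|Z|\tau_{\{0\}}(|A_{i-1}-A_i|)$ acts on the constituent $\sigma$ of the $i$th factor by
\[ \sum_{\lambda,\rho}\nu(\lambda)K_\sigma(\lambda,\rho)|f_s(\lambda)-f_{s+1}(\rho)|. \]
Both $f_s(\lambda)$ and $f_{s+1}(\rho)$ have integral $1$ against $\nu(\lambda)K_\sigma(\lambda,\rho)$. Hence this sum is twice the integral of the positive part of their difference, which is $2\EV^s_\sigma((1-e^{-\Delta})_+)$.
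\end{proof}

\section{A sharp threshold theorem for operators}

No group appears in this section, and $V$ is a Hilbert space whose finite dimension $d$ may vary arbitrarily along the sequence. For diagonal operators, the following is a form of the theorems of Bourgain \cite[Appendix]{Fr} and of \cite{KLLM}.

\begin{theorem}\label{threshold} Let $n\to\infty$, and let $F,F_1,\dots,F_n$ be self-adjoint operators of norm at most $1$ on $V^{\otimes n}$. Suppose that $F$ commutes with permutations of the factors, that $F_k$ acts only on the first $n-k$ factors, and that the following hold.
\begin{enumerate}[\rm(i)]
\item $F-F_1=u+v$, where $\|u\|=O(1)$, $\|u\|_1=O(1/n)$, and $\|v\|_2^2=o(1/n)$.
\item For fixed $k\geq1$ and $\kappa>0$, the spectral projection $P$ of $\tau_{[n-k]}((F-F_k)^2)$ for $[\kappa,\infty)$ satisfies $\tau(P)=o(n^{-k})$.
\end{enumerate}
Then $\|F-\tau(F)\|_2\to0$.
\end{theorem}

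Write $\tau_i=\tau_{\{i\}}$. We use the orthogonal Efron--Stein decomposition
\[ F=\sum_{S\subseteq[n]}F^{=S},\qquad F^{=S}=\prod_{i\in S}(1-\tau_i)\prod_{i\notin S}\tau_i\,F. \]
By symmetry and (i),
\[ \sum_S|S|\,\|F^{=S}\|_2^2=n\|F-\tau_nF\|_2^2\leq n\|F-F_1\|_2^2=O(1). \]
So the sets with $|S|>k_0$ contribute $O(1/k_0)$ to $\|F\|_2^2$, and we may treat one size at a time. Fix $k\geq1$, and regard $h=F^{=[k]}$ as an element of $\End(V^{\otimes k})$. On this space put $\langle a,a'\rangle=n^k\tau(a^*a')$. Our task is to prove that
\begin{equation}\label{task} \langle h,h\rangle\to0. \end{equation}
From now on, implied constants may depend on $k$. Put $N=d/n$ and $m=\lfloor n/k\rfloor$.

In an orthonormal basis, $a\in\End(V^{\otimes k})$ is an array with row indices $p_1,\dots,p_k$ and column indices $q_1,\dots,q_k$. For $x\in\{0,1,2\}^k$, let
\[ \cR(x)=\{p_j:x_j\geq1\}\cup\{q_j:x_j=2\},\qquad|x|=\#\{j:x_j=1\}. \]
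The {\it flattening} $M_x(a)$ is the same array, read as a matrix whose row indices are those in $\cR(x)$ and whose column indices are the others. Define
\[ \Lambda_x(a)=N^{|x|-k}M_x(a)M_x(a)^*,\qquad\mu_x(a)=N^{-|x|}\Tr(\Lambda_x(a)^2). \]
In particular $\Lambda_{(0,\dots,0)}(a)=\langle a,a\rangle$ and $\mu_{(2,\dots,2)}(a)=\langle a,a\rangle^2$. If $y\leq x$ coordinatewise, then the unnormalized partial trace over the indices in $\cR(x)\smallsetminus\cR(y)$ takes
\begin{equation}\label{ptrace} N^{-|x|}\Lambda_x(a)\quad\text{to}\quad N^{-|y|}\Lambda_y(a). \end{equation}

We will flatten one factor at a time. Let $a$ be a rectangular matrix with entries in $\End(V)$, whose two indices we call $p$ and $q$. Let $a^{(1)}$ be the usual scalar block matrix. Let $a^{(0)}$, respectively $a^{(2)}$, be the scalar matrix in which $p$ and $q$ are both column indices, respectively both row indices. With $\tau$ applied entrywise,
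\begin{equation}\label{rowcol} a^{(0)}a^{(0)*}=d\,\tau(aa^*),\qquad a^{(2)*}a^{(2)}=d\,\tau(a^*a). \end{equation}

\begin{lemma}\label{bounded} For every $x$ we have $\|\Lambda_x(h)\|=O(1)$.
\end{lemma}

\begin{proof} Let $B$ be a rectangular matrix whose entries are permutation invariant elements of $\End(V^{\otimes m})$, and let $a=B^{=\{1\}}$. Then $\|a^{(1)}\|\leq2\|B\|$. Orthogonality of the Efron--Stein components gives the matrix inequalities $m\,\tau(aa^*)\leq\tau(BB^*)$ and $m\,\tau(a^*a)\leq\tau(B^*B)$. So by \eqref{rowcol}, $a^{(0)}$ and $a^{(2)}$ have norm at most $\sqrt{d/m}\,\|B\|$.

Choose $k$ disjoint blocks of size $m$ in $[n]$, and take the normalized partial trace of $F$ over the remaining factors. Apply the preceding step to one block after another, treating the indices of the other blocks as matrix indices. This gives $\|M_x(h)\|^2\leq4^k(d/m)^{k-|x|}$, and hence $\|\Lambda_x(h)\|\leq(4n/m)^k$.
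\end{proof}

The next lemma uses the fourth moment case of the noncommutative Rosenthal inequality \cite{JX}, whose short proof we include. The idea of iterating such inequalities by means of flattenings goes back to Haagerup and Pisier \cite{HP}; see also \cite{BLNH}.

\begin{lemma}\label{dual} Let $1\leq j\leq k$. If $\langle a,a\rangle=O(1)$, then
\[ |\langle a,h\rangle|\leq O(1)\Bigl(\sum_{x:\,x_j=1}\mu_x(a)\Bigr)^{1/4}+o(1). \]
\end{lemma}

\begin{proof} By symmetry we may take $j=k$. Write $s(M)=\Tr((MM^*)^2)$ for the fourth power of the Schatten norm, so that $\mu_x(a)=N^{|x|-2k}s(M_x(a))$. The map $\tau_i$ is an average of conjugations by unitaries on the $i$th factor, and these preserve $s(M_x(a))$. So replacing $a$ by $\prod_i(1-\tau_i)a$ multiplies each $\mu_x(a)$ by at most $16^k$. It does not change $\langle a,h\rangle$ or increase $\langle a,a\rangle$. Hence we may assume that $\tau_ia=0$ for all $i$.

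Let $c$ be a rectangular matrix with traceless entries in $\End(V)$. Let $c_i$ be its copy on the $i$th factor of $V^{\otimes m}$, and put $B=\sum_ic_i$. We expand $(\Tr\otimes\tau)((BB^*)^2)$. Terms in which some index occurs exactly once vanish. The terms with all four indices equal contribute $(m/d)s(c^{(1)})$. By \eqref{rowcol}, the patterns $c_1c_1^*c_2c_2^*$ and $c_1c_2^*c_2c_1^*$ have traces $d^{-2}s(c^{(0)})$ and $d^{-2}s(c^{(2)})$. By the Cauchy--Schwarz inequality, the trace of $(c_1c_2^*)^2$ is at most the latter in absolute value. Therefore
\begin{equation}\label{rosenthal} d^{-m}s(B)\leq N^{-2}s(c^{(0)})+N^{-1}s(c^{(1)})+2N^{-2}s(c^{(2)}). \end{equation}

Choose disjoint blocks $J_1,\dots,J_{k-1}$ of size $m$ in $[n-1]$. Let $H$ be the sum of the copies of $a$ on the factors $(i_1,\dots,i_{k-1},n)$, over all choices of $i_l\in J_l$. Apply \eqref{rosenthal} to each block in turn. The normalization of the trace on the last factor contributes $1/d=1/(nN)$, so
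\[ n\|H\|_4^4\leq2^k\sum_{x:\,x_k=1}\mu_x(a). \]
The summands of $H$ are orthogonal, so $n\|H\|_2^2\leq\langle a,a\rangle$. Also $\tau(H^*F)=m^{k-1}\tau(a^*h)$ and $\tau(H^*F_1)=0$. H\"older's inequality now gives
\[ |\langle a,h\rangle|\leq O(n)\bigl(\|H\|_4\|u\|_{4/3}+\|H\|_2\|v\|_2\bigr). \]
By hypothesis (i), $\|u\|_{4/3}=O(n^{-3/4})$ and $\|v\|_2=o(n^{-1/2})$, and the lemma follows.
\end{proof}

As we will see, hypothesis (ii) controls $\mu_x(h)$ directly when $x\in\{0,1\}^k$ is nonzero. The difficulty caused by noncommutativity lies in the flattenings in which both $0$ and $2$ occur. The following lemma lets us remove the $2$'s one at a time. We write $\wedge$ and $\vee$ for the coordinatewise minimum and maximum.

\begin{lemma}\label{meet} Suppose that $\|\Lambda_z(h)\|\leq C$ for all $z$. Given $x$, define $a$ by $M_x(a)=\Lambda_x(h)M_x(h)$. Then $\langle a,h\rangle=\mu_x(h)$, $\langle a,a\rangle\leq C^3$, and
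\[ \mu_{x'}(a)\leq C^4\mu_{x\wedge x'}(h)\quad\text{for every }x'. \]
\end{lemma}

\begin{proof} The first two assertions follow at once from the definitions. Put $y=x\wedge x'$ and $z=x\vee x'$. Then
\[ \cR(z)\smallsetminus\cR(x')=\cR(x)\smallsetminus\cR(y),\qquad|z|-|x'|=|x|-|y|. \]
Write $\Lambda=\Lambda_x(h)\otimes1$, acting on the indices in $\cR(z)$. Then
\[ \Lambda_z(a)=\Lambda\,\Lambda_z(h)\,\Lambda\leq C\Lambda^2\leq C^2\Lambda. \]
Take the partial trace over $\cR(z)\smallsetminus\cR(x')$. By \eqref{ptrace} the two sides acquire the same power of $N$, so
\[ \Lambda_{x'}(a)\leq C^2\Lambda_y(h)\otimes1. \]
With $y$ in place of $x'$, this also gives $\Lambda_y(a)\leq C^2\Lambda_y(h)$. Using \eqref{ptrace} once more,
\[ \mu_{x'}(a)\leq C^2N^{-|x'|}\Tr\bigl(\Lambda_{x'}(a)(\Lambda_y(h)\otimes1)\bigr)=C^2N^{-|y|}\Tr\bigl(\Lambda_y(a)\Lambda_y(h)\bigr)\leq C^4\mu_y(h). \qedhere \]
\end{proof}

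\begin{proof}[Proof of Theorem \ref{threshold}] We show that $\mu_x(h)\to0$ for every $x\neq(0,\dots,0)$, by induction on the number of coordinates equal to $2$. The case $x=(2,\dots,2)$ is \eqref{task}.

Suppose first that $x\in\{0,1\}^k$, and let $l=|x|\geq1$. By \eqref{rowcol}, $\Lambda=\Lambda_x(h)$ is $n^{k-l}$ times the normalized partial trace of $h^2$ over the factors with $x_j=0$. Thus
\[ \mu_x(h)=n^l\tau(\Lambda^2),\qquad n^l\tau(\Lambda)=\langle h,h\rangle=O(1). \]
Regard $\Lambda$ as acting on the set $T$ of the last $l$ factors of $V^{\otimes n}$, and put
\[ F'=\sum_{S\supseteq T}F^{=S}=\sum_{R\subseteq T}(-1)^{|R|}\tau_R(F-F_l). \]
In the first expression, products of distinct summands are killed by $\tau_{[n-l]}$. Keeping only the sets $S$ of size $k$, we get
\[ \binom{n-l}{k-l}n^{l-k}\Lambda\leq\tau_{[n-l]}(F'^2). \]
In the second expression, operator convexity of the square gives $F'^2\leq2^l\sum_R\tau_R((F-F_l)^2)$. Fix $\kappa>0$. By hypothesis (ii), $\tau_{[n-l]}((F-F_l)^2)\leq\kappa+4P$ for a projection $P$ with $\tau(P)=o(n^{-l})$. Hence
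\[ \Lambda\leq O(1)\Bigl(\kappa+\sum_{R\subseteq T}\tau_R(P)\Bigr). \]
Together with Lemma \ref{bounded}, this gives
\[ \mu_x(h)\leq O(1)\,n^l\bigl(\kappa\,\tau(\Lambda)+\|\Lambda\|\tau(P)\bigr)=O(\kappa)+o(1). \]
As $\kappa$ was arbitrary, $\mu_x(h)\to0$.

Suppose next that $x_j=2$ for some $j$. By Lemmas \ref{bounded}, \ref{dual}, and \ref{meet},
\[ \mu_x(h)\leq O(1)\Bigl(\sum_{x':\,x'_j=1}\mu_{x\wedge x'}(h)\Bigr)^{1/4}+o(1). \]
Each $x\wedge x'$ has $j$th coordinate $1$. So it is nonzero and has fewer coordinates equal to $2$ than $x$ does. By induction the right side tends to $0$, which completes the proof.
\end{proof}

\end{document}
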